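\documentclass{article}

\usepackage{amssymb,amsmath,amsthm}
\usepackage{enumerate}
\usepackage[margin=1in]{geometry}
\usepackage[utf8]{inputenc}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\oo}{\mathfrak{o}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\Spec}{Spec}
\newcommand{\Tate}{\widehat{\rm Tor}}

\title{Pencils of surfaces, commuting matrices and the Huneke--Wiegand conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
\noindent Let $R$ be a one-dimensional local complete intersection of codimension two containing a field. We prove the Huneke--Wiegand conjecture for $R$: if $M$ is a torsion-free module with a rank and $M \otimes_R M^*$ is torsion-free, then $M$ is free. When $R$ is a domain we show that every finitely generated $R$-module is in fact Tor-rigid. The proof places the curve on a member of the pencil of surfaces which defines it, and reduces an inequality between lengths of Tor modules on that surface to a parameter count for pairs of commuting matrices. As applications we obtain the non-vanishing of self-extensions in every degree and a criterion for freeness in higher dimension.
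\end{abstract}

\tableofcontents

\section{Introduction}

Modules over a curve singularity can often be understood by rewriting them as tuples of matrices. The cone over four general points of $\mathbb{P}^2$ is an intersection of two quadric surfaces, and G\'elinas \cite{Gel} classified its graded maximal Cohen--Macaulay modules by relating them both to the members of the pencil of quadrics and to the Four Subspace problem. In this paper we apply the first of these steps, passing to a member of the pencil, to an arbitrary intersection of two surfaces. A classification is then out of reach, but counting the parameters of pairs of commuting matrices is enough to settle a conjecture of Huneke and Wiegand for these rings.

The problem is the following. Let $R$ be a one-dimensional Gorenstein local domain, $M$ a finitely generated torsion-free module, and $M^* = \Hom_R(M,R)$. Huneke and Wiegand \cite{HW} conjectured in 1994 that $M \otimes_R M^*$ has torsion unless $M$ is free, and proved this for hypersurfaces.

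We say that a one-dimensional Noetherian local ring containing a field is a \emph{Gorenstein space curve} if its completion has the form $k[[x,y,z]]/(f,g)$. These are the complete intersections of codimension at most two or, by a theorem of Serre, the Gorenstein rings of embedding dimension at most three. They need not be reduced, and the field $k$ is arbitrary. A module is \emph{generically free} if it is free at each minimal prime, and it \emph{has a rank} if these free modules all have the same rank. Over a domain both conditions are automatic.

\begin{thm}\label{HW}
Let $R$ be a Gorenstein space curve and $M$ a finitely generated torsion-free $R$-module with a rank. If $M \otimes_R M^*$ is torsion-free, or if $\Ext^n_R(M,M) = 0$ for a single $n \geq 1$, then $M$ is free.
\end{thm}

Some restriction on $R$ is necessary, since counterexamples over Gorenstein domains were found in 2026; see Christensen--Gerko--Iyengar \cite{CGI}, and the account in \cite{Lyle} of their examples and those of Pham. Over complete intersections the conjecture was known for modules with bounded Betti numbers \cite{Cel}, for two-generated monomial ideals in numerical semigroup rings \cite{GL}, and for ideals under hypotheses on multiplicity or linkage \cite{HIW}. To our knowledge the case of codimension two was open, even for ideals.

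Theorem \ref{HW} follows from a statement about pairs of modules, which is our main result.

\begin{thm}\label{main}
Let $R$ be a Gorenstein space curve, and let $M, N$ be finitely generated $R$-modules such that $M$ has a rank and $N$ is generically free.
\begin{enumerate}[i.]
\item If $\Tor^R_n(M,N) = 0$ for one $n \geq 1$, then $\Tor^R_i(M,N) = 0$ for all $i \geq n$.
\item If $M$ and $N$ are torsion-free, then $M \otimes_R N$ is torsion-free if and only if $\Tor_i^R(M,N) = 0$ for all $i \geq 1$.
\end{enumerate}
\end{thm}

In codimension two, Murthy's rigidity theorem \cite{Mur} requires three consecutive vanishing Tor modules, and results of Dao \cite{Dao} and Celikbas \cite{Cel} lower this to two under hypotheses like ours. Part $ii.$ answers, for these rings, the question whether a torsion-free tensor product over a one-dimensional complete intersection domain forces Tor-independence; see \cite{CW}. We do not settle the conjecture for complete intersections of codimension three or more.

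The proof takes place on the surface $S = k[[x,y,z]]/(f)$. For a module $T$ of finite length and a generically free, torsion-free $R$-module $N$ we establish the inequality of lengths
\[
\ell \Tor_1^S(T,N) \geq \ell (T \otimes_S N),
\]
and we analyse the case of equality. Over a regular ring this would be an instance of the positivity of partial Euler characteristics, due to Serre and Lichtenbaum \cite{Lic}. Here $S$ may be arbitrarily singular, and both modules may have infinite projective dimension. We regard $N$ as a pair of commuting matrices over $k[[z]]$, that is, as an arc in a scheme of such pairs. The difference of the two lengths is the order along this arc of a rational function. A parameter count shows that the function has no poles in codimension one, and so its order is non-negative.

Section 2 collects background and the parameter counts. In section 3 we state the length inequality and deduce Theorems \ref{HW} and \ref{main} from it, leaving its proof to section 4. The last section gives further consequences and discusses the hypotheses.

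\section{Background}

Rings are commutative and Noetherian, and $\ell$ denotes length. Until section 5 the ring $R$ is a Gorenstein space curve, and $R$-modules are finitely generated. An $R$-module is maximal Cohen--Macaulay (MCM) if and only if it is torsion-free; we allow the zero module.

\subsection*{Complete resolutions and change of rings}

Let $N$ be an $R$-module with free resolution $F$. Since $R$ is Gorenstein of dimension one, $N$ has a complete resolution \cite{Buc}. This is an exact complex $C$ of finite free modules, indexed by $\Z$, with a chain map $C \to F$ which is bijective in degrees $\geq 1$. If $N$ is MCM we take it to be bijective in degree $0$ as well. The dual complex $C^*$ is exact. Tate homology is defined by
\[
\Tate_i(M,N) = {\rm H}_i(M \otimes_R C), \qquad i \in \Z.
\]
It vanishes when $M$ is free, has long exact sequences in $M$, and commutes with completion. The natural map $\Tate_i(M,N) \to \Tor_i^R(M,N)$ is bijective for $i \geq 2$ and injective for $i = 1$. The modules $N_j = \coker(C_{j+1} \to C_j)$ are MCM, and
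\begin{equation}\label{shift}
\Tate_{j+i}(M,N) \cong \Tor_i^R(M,N_j) \qquad \text{for } i \geq 1,\ j \in \Z.
\end{equation}

Suppose that $N$ is generically free and that $\p$ is a minimal prime. Then $(N_j)_\p$ is free for $j \geq 1$. Free $R_\p$-modules are injective, so descending induction shows that $(N_j)_\p$ is free for every $j$. Thus all the $N_j$ are generically free, and the modules $\Tate_i(M,N)$ have finite length.

\begin{prop}[Avramov--Buchweitz, {\cite[Thm 4.9]{AB}}]\label{AB}
Over a local complete intersection, if $\Tor_i(M,N) = 0$ for $i \gg 0$, then $\Tate_i(M,N) = 0$ for all $i \in \Z$.
\end{prop}

Next let $h$ be a nonzerodivisor in a ring $\Lambda$, and put $\overline{\Lambda} = \Lambda/(h)$. For any two $\overline{\Lambda}$-modules, finitely generated or not, there is a natural change of rings sequence (see \cite{Mur})
\begin{equation}\label{cor}
\cdots \to \Tor^{\overline{\Lambda}}_{i-1} \to \Tor^{\Lambda}_{i} \to \Tor^{\overline{\Lambda}}_{i} \to \Tor^{\overline{\Lambda}}_{i-2} \to \Tor^{\Lambda}_{i-1} \to \cdots .
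\end{equation}

We also use three standard results over a local ring $D$, all of which can be found in \cite{BH}. We write $I_s(u)$ for the ideal of $s \times s$ minors of a matrix $u$, with $I_0(u) = D$.
\begin{enumerate}[i.]
\item (Buchsbaum--Eisenbud) A complex $0 \to D^s \xrightarrow{u} D^{s+n} \xrightarrow{d} D^n$ is acyclic if the ideals $I_s(u)$ and $I_n(d)$ have grade at least two. The unit ideal has infinite grade.
\item (New Intersection Theorem) A nonzero $D$-module of finite length has projective dimension at least $\dim D$.
\item (Serre) Let $\mathbf{x}$ be a sequence of $r$ elements and $W$ a finitely generated module with $\ell(W/\mathbf{x}W) < \infty$. If $\dim W < r$, then the Koszul homology ${\rm H}_*(\mathbf{x};W)$ has Euler characteristic zero.
\end{enumerate}

\subsection{The commuting matrix problem}

Let $\F$ be an algebraically closed field. An $\F[x,y]$-module structure on $\F^m$ is a pair $(a,b)$ of commuting $m \times m$ matrices. Classifying these pairs is a wild problem, as Gelfand and Ponomarev showed in \cite{GP}, but the number of parameters is known.

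\begin{thm}[Motzkin--Taussky \cite{MT}, Gerstenhaber \cite{Ger}]\label{commuting}
The variety of pairs of commuting $m \times m$ matrices is irreducible of dimension $m^2 + m$.
\end{thm}

Fix a nonzero polynomial $f \in \F[x,y]$, not necessarily reduced. Let $X_m(f)$ be the variety of commuting pairs with $f(a,b) = 0$. Let $Z_m(f) \subseteq X_m(f)$ be the closed subset of modules $W$ whose support contains the origin, that is, for which $W \neq (x,y)W$.

We need an upper and a lower bound. Both are matrix versions of familiar estimates for Hilbert schemes of planar curves \cite{AIK}. The bound on nilpotent pairs used in the first is sharp, see Baranovsky \cite{Bar}.

\begin{lem}\label{upper}
We have $\dim Z_m(f) \leq m^2 - 1$.
\end{lem}
\begin{proof}
For $n \geq 1$ let $\mathcal{U}_n$ be the variety of pairs of commuting nilpotent $n \times n$ matrices. There are finitely many nilpotent conjugacy classes $O$. The centralizer of $a \in O$ is a vector space of dimension $n^2 - \dim O$. It contains the identity, so its nilpotent elements form a proper closed subset. Hence $\dim \mathcal{U}_n \leq n^2 - 1$.

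A module in $Z_m(f)$ is a direct sum of nonzero modules of dimensions $m_0, m_1, \ldots, m_s$, where the first is supported at the origin and each of the others at one point of the curve $f = 0$. There are finitely many possibilities for the $m_j$, and we fix one. The corresponding block diagonal pairs form a set of dimension at most
\[
s + \sum_{j=0}^s (m_j^2 - 1) = \sum_{j=0}^s m_j^2 - 1.
\]
This set is stable under $\prod_j GL_{m_j}$, so taking all of its $GL_m$-conjugates raises the dimension by at most $m^2 - \sum_j m_j^2$.
\end{proof}

\begin{lem}\label{lower}
Let $\cO_1, \ldots, \cO_s$ be completed local rings of $\F[x,y]/(f)$ at closed points, repetitions allowed. Let $g \in \F[x,y]$ be a nonzerodivisor and a non-unit in each $\cO_j$. Let $W = \bigoplus_j \cO_j/g\cO_j$, of dimension $m$. Then $W$, written in any basis, lies on an irreducible component of $X_m(f)$ of dimension at least $m^2$.
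\end{lem}
\begin{proof}
Choose distinct nonzero scalars $c_1, \ldots, c_s$, and let $\varepsilon$ act on $\cO_j$ as $g/c_j$. Then $\cO_j$ is finite and free over $\F[[\varepsilon]]$, and by Nakayama's lemma it is generated by $1$ over $\F[[\varepsilon]][x,y]$. Lifting the basis of $W$ to $\bigoplus_j \cO_j$ gives a morphism $\Spec \F[[\varepsilon]] \to X_m(f)$ which sends the closed point to $W$.

Over $\F((\varepsilon))$ the summands are cyclic, and $g$ acts on them by the distinct scalars $c_j\varepsilon$. Their annihilators are therefore pairwise comaximal, and the direct sum is cyclic. Since $\F$ is infinite, some $e \in \F^m$ is a cyclic vector for it.

Let $U$ be the open subset of the variety of all commuting pairs on which $e$ is cyclic. On $U$ the condition $f(a,b) = 0$ is equivalent to the $m$ equations $f(a,b)e = 0$. By Theorem \ref{commuting}, each component of $U \cap X_m(f)$ has dimension at least $m^2$. One of them contains the image of the generic point of $\Spec \F[[\varepsilon]]$, and its closure contains $W$.
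\end{proof}

\section{Rigidity of Tor}

\subsection{The length inequality}\label{setup}

Assume that $R$ is complete, say $R = Q/J$ with $Q = k[[x,y,z]]$. By prime avoidance we may choose the coordinates so that $z$ is a nonzerodivisor on $R$. Put
\[
P = k[[z]], \qquad A = P[x,y], \qquad \oo = (x,y,z) \subset A.
\]
Then $R$ is finite and free over $P$, and $A \to R$ is surjective by Nakayama's lemma. As $Q$ is the $\oo$-adic completion of $A$, the kernel of $A \to R$ generates $J$, and so it contains two elements $f, g$ which generate $J$. We fix them, and set
\[
S = Q/(f), \qquad R = S/(g).
\]
The following will be proved in section \ref{proofsection}.

\begin{thm}\label{inequality}
Let $T$ be an $R$-module of finite length and $N$ a generically free MCM $R$-module. Then
\[
\ell \Tor_1^S(T,N) \geq \ell (T \otimes_S N).
\]
If equality holds, then $\Tor_2^S(T,N) = 0$.
\end{thm}

\begin{cor}\label{step}
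For $T$ and $N$ as above, if $\Tor_1^R(T,N) = 0$ then $\Tor_2^R(T,N) = 0$.
\end{cor}
\begin{proof}
The sequence (\ref{cor}) for $S \to R$ ends with
\[
\Tor_2^S(T,N) \to \Tor_2^R(T,N) \to T \otimes_R N \xrightarrow{\alpha} \Tor_1^S(T,N) \to \Tor_1^R(T,N) \to 0.
\]
By hypothesis $\alpha$ is surjective, so equality holds in Theorem \ref{inequality}. Hence $\alpha$ is bijective and $\Tor_2^S(T,N) = 0$, which forces $\Tor_2^R(T,N) = 0$.
\end{proof}

\subsection{Modules with a rank}

We no longer assume that $R$ is complete.

\begin{thm}\label{tate}
Let $M$ be an $R$-module with a rank and $N$ a generically free $R$-module. If $\Tate_n(M,N) = 0$ for one $n \in \Z$, then $\Tate_i(M,N) = 0$ for all $i \in \Z$.
\end{thm}
\begin{proof}
The minimal primes of the completion contract to minimal primes of $R$. The hypotheses are therefore preserved by completion, and we may assume $R$ complete.

A first syzygy $M'$ of $M$ is torsion-free and has a rank $r$. Clearing denominators gives an exact sequence $0 \to M' \to R^r \to T \to 0$ with $T$ of finite length. It follows that
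\[
\Tate_i(M,N) \cong \Tate_{i-1}(M',N) \cong \Tate_i(T,N) \qquad \text{for all } i \in \Z.
\]
By (\ref{shift}), Corollary \ref{step} applied to $T$ and $N_{i-1}$ says that $\Tate_i(T,N) = 0$ implies $\Tate_{i+1}(T,N) = 0$. Hence $\Tate_i(M,N) = 0$ for all $i \geq n$, and Proposition \ref{AB} gives the remaining degrees.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
For $i.$, the hypothesis gives $\Tate_n(M,N) = 0$. By Theorem \ref{tate} we then have $\Tor_i^R(M,N) \cong \Tate_i(M,N) = 0$ for all $i \geq 2$.

For $ii.$, let $C$ be a complete resolution of the MCM module $N$. Then
\[
\Tate_0(M,N) = \ker\big(M \otimes_R N \to M \otimes_R C_{-1}\big).
\]
This kernel has finite length and the target is torsion-free, so the kernel is the torsion submodule of $M \otimes_R N$. Also $\Tate_i(M,N) \cong \Tor_i^R(M,N)$ for $i \geq 1$. Both implications now follow from Theorem \ref{tate}.
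\end{proof}

\begin{proof}[Proof of Theorem \ref{HW}]
Let $C$ be a complete resolution of $M$. The complex with $(C_{-1-i})^*$ in degree $i$ is a complete resolution of $M^*$, so
\[
\Tate_i(M,M^*) \cong {\rm H}^{-1-i} \Hom_R(C,M).
\]
For $i = 0$ this is the torsion submodule of $M \otimes_R M^*$. For $i = -1-n$ with $n \geq 1$ it is $\Ext^n_R(M,M)$. Under either hypothesis, Theorem \ref{tate} shows that $\Hom_R(C,M)$ is exact. Exactness in degree zero means that every endomorphism of $M$ factors through the free module $C_{-1}$. Applying this to the identity shows that $M$ is free.
\end{proof}

\section{Proof of the length inequality}\label{proofsection}

We keep the notation of section \ref{setup}, and we may assume that $T$ and $N$ are nonzero. Put $B = A/(f)$. Then $S$ is flat over $B$ and $T \otimes_B S = T$, so that $\Tor_i^S(T,N) \cong \Tor_i^B(T,N)$ for all $i$.

\subsection{Reduction to commuting matrices}

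The module $N$ is free over $P$, say of rank $m$. We first place it in a family whose members avoid the origin outside a locus of codimension two.

\begin{prop}\label{family}
There exist a $P$-algebra $D$ which is a normal local domain, a $B \otimes_P D$-module $\cN$ which is free of rank $m$ over $D$, and a local homomorphism of $P$-algebras $D \to V$, with the following properties.
\begin{enumerate}[i.]
\item $V$ is a discrete valuation ring, finite and free over $P$, and $\cN \otimes_D V \cong N \otimes_P V$ as $B \otimes_P V$-modules.
\item $\cN_\p = \oo\, \cN_\p$ for every prime $\p \subset D$ of height at most one.
\end{enumerate}
\end{prop}
\begin{proof}
Let $\mathcal{X}$ be the affine $P$-scheme of pairs $(a,b)$ of commuting $m \times m$ matrices with $f(a,b) = 0$. It is of finite type over $P$, and it carries a tautological $B$-module which is free of rank $m$ over $\cO_{\mathcal{X}}$. A $P$-basis of $N$ defines a section $\sigma: \Spec P \to \mathcal{X}$.

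Let $\F$ be an algebraic closure of $k((z))$. The module $N[z^{-1}]$ is a direct sum of copies of the rings $R_{\mathfrak{q}}$, with $\mathfrak{q}$ a minimal prime, because $N$ is generically free. The elements $f,g$ generate the kernel of $A \to R$ locally at $\oo$, so each $R_{\mathfrak{q}}$ is an Artinian localization of $k((z))[x,y]/(f,g)$. Hence $N \otimes_P \F$ has the form considered in Lemma \ref{lower}. It therefore lies on an irreducible component of the geometric generic fibre of $\mathcal{X}$ of dimension at least $m^2$.

Let $Y \subseteq \mathcal{X}$ be the closure of the image of this component, with its reduced structure. It is integral, it contains the section $\sigma$, and its generic fibre over $P$ has dimension at least $m^2$. The normalization $\widetilde{Y} \to Y$ is finite, since $P$ is excellent.

Choose a point of $\widetilde{Y}$ above the generic point of $\sigma$, and let $V$ be the integral closure of $P$ in its residue field. As $P$ is complete, $V$ is a discrete valuation ring, finite and free over $P$. As $\widetilde{Y} \to Y$ is finite, we obtain a morphism $\Spec V \to \widetilde{Y}$ lying over $\sigma$. Let $D$ be the local ring of $\widetilde{Y}$ at the image of the closed point, and let $\cN$ be the pullback of the tautological module. Then $i.$ holds.

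If $z \notin \p$ then $ii.$ is clear, because $z \in \oo$. A prime $\p$ of height one containing $z$ is the generic point of a component of the special fibre of $\widetilde{Y} \to \Spec P$. By Chevalley's theorem on fibre dimension, this component has dimension at least $m^2$. So does its image in $\mathcal{X}$, since $\widetilde{Y} \to \mathcal{X}$ is finite.

The reduction $\bar f \in k[x,y]$ of $f$ is nonzero, because $Q/(f,g,z)$ is Artinian. By Lemma \ref{upper}, applied over an algebraic closure of $k$, the locus $Z_m(\bar f)$ in the special fibre of $\mathcal{X}$ has dimension at most $m^2 - 1$. Thus $\p$ maps to a point outside this locus. This says that $(\cN/\oo\,\cN) \otimes_D \kappa(\p) = 0$, and Nakayama's lemma gives $ii$.
\end{proof}

Property $ii.$ will be used through the following observation. Let $\cM$ be a $B \otimes_P D'$-module which is finitely generated over a $P$-algebra $D'$. Then
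\begin{equation}\label{away}
\cM = \oo\,\cM \quad \Longrightarrow \quad \Tor_*^A(T,\cM) = 0 \ \text{ and } \ \Tor_*^B(T,\cM) = 0.
\end{equation}
Indeed, some element of $1 + \oo(A \otimes_P D')$ annihilates $\cM$. It acts invertibly on these Tor modules, because a power of $\oo$ annihilates $T$.

\subsection{Two lemmas on lengths}

The element $\delta$ in the next proof is Cayley's determinant of a complex, or the multiplier of Buchsbaum and Eisenbud \cite{BE}.

\begin{lem}\label{det}
Let $D$ be a normal local domain and $D \to V$ a local homomorphism to a discrete valuation ring. Let $K$ be a complex of finite free $D$-modules in degrees $\geq 0$. Assume that $K_\p$ is exact for all primes of height at most one, and that each ${\rm H}_i(K \otimes_D V)$ has finite length. Then
\[
\ell\, {\rm H}_1(K \otimes_D V) \geq \ell\, {\rm H}_0(K \otimes_D V).
\]
If equality holds, then:
\begin{enumerate}[i.]
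\item ${\rm H}_1(K) = 0$, and ${\rm H}_0(K)$ has projective dimension at most two.
\item There is a complex $K'$ satisfying the same hypotheses as $K$, with ${\rm H}_i(K') \cong {\rm H}_{i+2}(K)$ and ${\rm H}_i(K' \otimes_D V) \cong {\rm H}_{i+2}(K \otimes_D V)$ for all $i \geq 0$.
\end{enumerate}
\end{lem}
\begin{proof}
Write $d_i: K_i \to K_{i-1}$ for the differentials, and let $n$ and $n+s$ be the ranks of $K_0$ and $K_1$. The image of $d_2 \otimes V$ is a free $V$-module of rank $s$. By Nakayama's lemma it is generated by the images of $s$ basis vectors of $K_2$. Let $u: D^s \to K_1$ be the restriction of $d_2$ to their span, so that $u \otimes V$ is injective. If $v$ denotes the valuation of $V$, then
\begin{equation}\label{minors}
\ell\, {\rm H}_0(K \otimes_D V) = v\big(I_n(d_1)V\big), \qquad \ell\, {\rm H}_1(K \otimes_D V) = v\big(I_s(u)V\big).
\end{equation}
The second formula holds because ${\rm H}_1(K \otimes_D V)$ is the torsion submodule of $\coker(u \otimes V)$.

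Over the fraction field of $D$ the map $d_1$ is surjective, and its kernel has dimension $s$. The $s$-th exterior power of this kernel is spanned by the vector $w \in \bigwedge^s K_1$ whose coordinates are the signed complementary $n \times n$ minors of $d_1$. Since $d_1u = 0$, we have $\bigwedge^s u = \delta w$ for some $\delta$ in the fraction field.

At a prime $\p$ of height one the map $d_1$ is surjective. Some coordinate of $w$ is then a unit in $D_\p$, and so $\delta \in D_\p$. As $D$ is normal, $\delta \in D$. Therefore $I_s(u) = \delta I_n(d_1)$, and (\ref{minors}) gives
\[
\ell\, {\rm H}_1(K \otimes_D V) - \ell\, {\rm H}_0(K \otimes_D V) = v(\delta) \geq 0.
\]

Suppose that equality holds. Then $\delta$ is a unit, because $D \to V$ is local. The ideal $I_s(u) = I_n(d_1)$ lies in no prime of height at most one, so it has grade at least two by normality. The Buchsbaum--Eisenbud criterion shows that
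\[
L: \quad 0 \to D^s \xrightarrow{u} K_1 \xrightarrow{d_1} K_0
\]
is acyclic, which proves $i$.

In particular $d_2$ and the injective map $u$ have the same image, so $K_2 = D^s \oplus \ker d_2$. Thus $K$ is the direct sum of $L$ and the complex of free modules $\cdots \to K_3 \to \ker d_2$. Let $K'$ be the latter complex, reindexed to end in degree zero. Since $u$ and $u \otimes V$ are injective, $K'$ satisfies $ii$.
\end{proof}

The second lemma is the usual vanishing of Hochster's theta invariant on modules of finite length (compare \cite{HW}), in the relative form we need.

\begin{lem}\label{theta}
Let $D'$ be a $P$-algebra which is a local domain of dimension one or two. Let $\cM$ be a $B \otimes_P D'$-module, finite and free over $D'$, such that $\cM/\oo\,\cM$ has finite length over $D'$. Then $\Tor_2^B(T,\cM)$ and $\Tor_3^B(T,\cM)$ have the same finite length over $D'$.
\end{lem}
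\begin{proof}
The modules $\Tor_i^A(T,\cM)$ and $\Tor_i^B(T,\cM)$ are finitely generated over $D'$. By (\ref{away}) they vanish at non-maximal primes, so they have finite lengths, say $a_i$ and $b_i$. We claim that
\[
a_i = 0 \ \text{ for } i \geq 3, \qquad a_0 - a_1 + a_2 = 0.
\]
By induction on the length of $T$ it is enough to treat $T = k$, where $\Tor_i^A(k,\cM)$ is the Koszul homology ${\rm H}_i(x,y,z;\cM)$. The module ${\rm H}_3$ is a submodule of $\cM$ of finite length, and so it is zero. The image of $A \otimes_P D'$ in ${\rm End}_{D'}(\cM)$ is finite over $D'$, hence semilocal of dimension at most two. Serre's theorem, applied at each of its maximal ideals, shows that the Euler characteristic is zero. This proves the claim.

The sequence (\ref{cor}) for $A \to B$ and the pair $(T,\cM)$ now gives an exact sequence
\[
0 \to \Tor_3^B \to \Tor_1^B \to \Tor_2^A \to \Tor_2^B \to \Tor_0^B \to \Tor_1^A \to \Tor_1^B \to 0.
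\]
Since $b_0 = a_0$, counting lengths yields $b_2 - b_3 = a_0 - a_1 + a_2 = 0$.
\end{proof}

\subsection{Conclusion of the proof}

\begin{proof}[Proof of Theorem \ref{inequality}]
Put $t_i = \ell \Tor_i^S(T,N)$, and take $D$, $\cN$ and $V$ from Proposition \ref{family}. Let $F$ be a resolution of $T$ by finite free $B$-modules, and set $K = F \otimes_B \cN$. This is a complex of finite free $D$-modules, with
\[
{\rm H}_i(K) = \Tor_i^B(T,\cN), \qquad {\rm H}_i(K \otimes_D V) \cong \Tor_i^B(T,N) \otimes_P V.
\]
The second module has length $e\,t_i$ over $V$, where $e$ is the ramification index of $V$ over $P$. By Proposition \ref{family} and (\ref{away}), the complex $K$ is exact at all primes of height at most one. Lemma \ref{det} gives $t_1 \geq t_0$.

Suppose that $t_1 = t_0$, and let $K'$ be the complex provided by Lemma \ref{det}. Lemma \ref{theta}, applied to $N \otimes_P V$ over $V$, gives $t_3 = t_2$. So $K'$ also falls under the case of equality in Lemma \ref{det}. It follows that ${\rm H}_3(K) = {\rm H}_1(K') = 0$, and that
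\[
E = {\rm H}_2(K) = {\rm H}_0(K')
\]
has projective dimension at most two.

Assume that $E \neq 0$, and let $\p$ be minimal in its support. The height of $\p$ is at least two, since $K$ is exact at primes of smaller height. It is at most two by the New Intersection Theorem. Thus $D_\p$ has dimension two, and $\cN_\p/\oo\,\cN_\p$ has finite length by Proposition \ref{family}. Lemma \ref{theta}, applied to $\cN_\p$ over $D_\p$, gives
\[
\ell(E_\p) = \ell\big({\rm H}_3(K)_\p\big) = 0,
\]
a contradiction. Hence $E = 0$. Then ${\rm H}_0(K' \otimes_D V) = E \otimes_D V = 0$, and so $t_2 = 0$.
\end{proof}

\section{Relations with complexity and with higher dimension}

Recall that over a complete intersection of codimension at most two, a module has complexity zero if its projective dimension is finite, complexity two if its Betti numbers are unbounded, and complexity one otherwise.

\begin{cor}
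Let $R$ be a Gorenstein space curve which is a domain, and let $M, N$ be torsion-free $R$-modules, neither of them free. If $M \otimes_R N$ is torsion-free, then $M$ and $N$ both have bounded Betti numbers.
\end{cor}
\begin{proof}
By Theorem \ref{main} the modules are Tor-independent. The sum of their complexities is then at most the codimension of $R$, by \cite[Sections 5--6]{AB}. Neither complexity is zero, since an MCM module of finite projective dimension is free.
\end{proof}

The next result extends a theorem of Auslander \cite{Aus} for normal domains, and the proof uses his argument. It applies in particular to every complete intersection of codimension two containing a field, in any dimension.

\begin{cor}
Let $R$ be a Gorenstein local ring containing a field, such that $R_\p$ has embedding dimension at most three for each prime $\p$ of height one. Let $M$ be a finitely generated torsion-free $R$-module with a rank. If $M \otimes_R M^*$ is reflexive, then $M$ is free.
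\end{cor}
\begin{proof}
By Theorem \ref{HW} the module $M$ is free at all primes of height at most one. The natural map $\eta: M \otimes_R M^* \to \Hom_R(M,M)$ is therefore bijective at these primes, and it is injective because its source is torsion-free. The source has depth at least two at each prime in the support of $\coker \eta$. Hence $\Ext^1_R(\coker \eta, M \otimes_R M^*) = 0$, and $\eta$ splits. The torsion module $\coker \eta$ is then a summand of the torsion-free module $\Hom_R(M,M)$, so it is zero. Thus the identity of $M$ lies in the image of $\eta$, and $M$ is free.
\end{proof}

We close with three comments on the hypotheses.

First, the rank condition cannot be omitted. Take the ring of four points $R = k[[x,y,z]]/(x^2-y^2, y^2-z^2)$ of \cite{Gel}, with $\operatorname{char} k \neq 2$, and a point module $L = R/\p$ with $\p$ a minimal prime. Then $L$ is generically free but not free, and $L^* \cong L$. So $L \otimes_R L^* \cong L$ is torsion-free.

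Second, the field was only used to present the completion as a flat algebra $P[[x,y]]/(f,g)$ over a complete discrete valuation ring $P$. Theorems \ref{HW} and \ref{main} hold, with the same proofs, for one-dimensional rings of mixed characteristic which admit such a presentation.

Third, the length inequality is particular to surfaces in three-space. Over $H = k[[x,y,u,v]]/(xy-uv)$, Dutta, Hochster and McLaughlin \cite{DHM} constructed a module $T$ of finite length and finite projective dimension which has intersection multiplicity $1$ with one of the planes $H/(x,u)$ and $H/(x,v)$. Call this plane $\Pi$. Since $\Pi$ has depth two, $\Tor_i^H(T,\Pi) = 0$ for $i \geq 2$. Choose $h$ annihilating $T$ and regular on $\Pi$, and put $S = H/(h)$ and $N = \Pi/h\Pi$. Then $\Tor_i^S(T,N) \cong \Tor_i^H(T,\Pi)$, so that $\ell \Tor_1^S(T,N) = \ell(T \otimes_S N) - 1$. Curves of higher codimension will therefore need a further idea.

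\end{document}
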